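\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Long exact sequence for projective twists]
{Seidel's long exact sequence for projective twists on closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Seidel's long exact sequence describes the effect of the Dehn twist along a Lagrangian sphere on Floer cohomology. Oh extended it to closed Calabi-Yau manifolds. We replace the sphere by any simply connected compact rank one symmetric space and, when its dimension is even, allow an arbitrary closed symplectic manifold. In particular, the twist along an unobstructed Lagrangian $\C P^m$, $\mathbb HP^m$ or $\mathbb OP^2$ acts on the Fukaya category as the $\mathbb P$-twist, as Huybrechts and Thomas predicted for $\C P^m$. Both the connecting maps and the bounding cochain on the twisted Lagrangian are identified.
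\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with the exact sequence that this paper extends.

\subsection{Dehn twists and the sequences of Seidel and Oh}

A parametrized Lagrangian sphere $Q$ in a symplectic manifold $(M,\omega)$ determines a Dehn twist $\tau$.

\begin{thm}[Seidel \cite{Se}, Oh \cite{Oh}]\label{old}
Suppose that $M$ is exact with convex boundary and $Q,L_0,L_1$ are exact, or that $M$ is a closed Calabi-Yau manifold and they are Calabi-Yau Lagrangian branes. Then there is a long exact sequence
$$
\to HF(\tau L_0,L_1)\to HF(L_0,L_1)\to HF(Q,L_1)\otimes HF(L_0,Q)\to .
$$
\end{thm}

In the second case the groups depend on bounding cochains, and $\tau L_0$ carries the push-forward of the bounding cochain of $L_0$.

We work in the Fukaya category of \cite{FOOO,Fu}, over the Novikov field $\Lambda$ with real coefficients. A background class in $H^2(M;\Z_2)$ is fixed. A \emph{brane} is a closed, oriented, relatively spin Lagrangian with a bounding cochain. Gradings are modulo $2$, except in the \emph{Calabi-Yau setting}. By this we mean that $M$ has a quadratic complex volume form, Lagrangians are graded, and bounding cochains have degree one.

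\subsection{Projective twists and $\mathbb P$-twists}

The definition of $\tau$ uses only the periodicity of the geodesic flow, so it applies to other Lagrangians \cite{Se0}.

\begin{defn}
A \emph{rank one Lagrangian} is a Lagrangian submanifold $Q\subset M$ with a diffeomorphism to $S^n$ ($n\ge2$), or to $\C P^m$, $\mathbb HP^m$ or $\mathbb OP^2$. We put $\ell=1$ for a sphere and $\ell=2$ for a projective space. We write $n=\dim Q$ and $H^*(Q;\R)=\R[x]/(x^{m+1})$.
\end{defn}

The associated twist $\tau$ is recalled in section \ref{sec:twist}. Suppose that $Q$ is a brane, and consider the functor
$$
\CP(L)=CF(Q,L)\otimes Q
$$
with its evaluation $ev:\CP\to\id$. The spherical twist is $T_Q=\Cone(ev)$. For a projective space, the algebra $HF(Q,Q)$ is generated by a lift of $x$, again denoted by $x$. The $\mathbb P$-twist of Huybrechts and Thomas \cite{HT} is
$$
P_Q=\Cone\Big(\Cone\big(\CP[-\deg x]\xrightarrow{\,x\otimes1-1\otimes x\,}\CP\big)\xrightarrow{\,ev\,}\id\Big).
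$$
They predicted that $\mathbb P$-twists are mirror to twists along Lagrangian $\C P^m$. Harris \cite{Ha} formulated the conjecture $\tau_*\cong P_Q$ for $A_\infty$ categories and proved it for $m=1$, where $\tau$ is the square of a Dehn twist. Mak and Wu \cite{MW} obtained the predicted iterated cone for exact and monotone manifolds, in characteristic two, up to the determination of the connecting maps in general. This leaves out the closed Calabi-Yau manifolds from which the prediction came.

\subsection{The main result and the bounding cochain issue}

\begin{thm}\label{main}
Let $(M,\omega)$ be any closed connected symplectic manifold, and let $Q\subset M$ be a rank one Lagrangian which is a brane. If $Q$ is a sphere of odd dimension, assume the Calabi-Yau setting. Then
$$
\tau_*\cong T_Q\quad(\ell=1),\qquad\qquad \tau_*\cong P_Q\quad(\ell=2)
$$
as $A_\infty$ functors. In particular, for all branes $L_0,L_1$ there is a long exact sequence
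\begin{equation}\label{les}
\to HF(\tau L_0,L_1)\to HF(L_0,L_1)\to \Ext^*_S\big(HF(Q,L_0),HF(Q,L_1)\big)\to ,
\end{equation}
where $S=\Lambda$ for a sphere and $S=\Lambda[x]$ for a projective space. In the Calabi-Yau setting these statements are $\Z$-graded.
\end{thm}

For a sphere in the Calabi-Yau setting, Poincar\'e duality turns \eqref{les} into the non-anchored form of Oh's sequence. The description of $\mathbb P$-twists through $\Lambda[x]$ is Segal's \cite{Sg}.

The assumption that $Q$ is a brane is what is needed to define $P_Q$. It is automatic for $\mathbb HP^m$ and $\mathbb OP^2$ in the Calabi-Yau setting, since $H^2(Q)=0$. We do not treat obstructed $Q$, real projective spaces, or bulk deformations.

We deduce the theorem from a statement about $X=M^-\times M$. Let $\Delta\subset X$ be the diagonal and let $P=Q\times Q$.

\begin{thm}\label{kernel}
Let $M$ be closed and connected, and let $Q$ be a relatively spin rank one Lagrangian of even dimension such that $P$ is unobstructed. Let $b$ be a bounding cochain on $\Delta$. Then there are branes
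$$
\Gamma_0=(\Delta,b),\quad\dots,\quad\Gamma_\ell=(\operatorname{graph}\tau,(\id\times\tau)_*b)
$$
in $X$ and exact triangles $P[\epsilon_j]\to\Gamma_j\to\Gamma_{j+1}\to$ for $0\le j<\ell$, with suitable shifts $\epsilon_j$.
\end{thm}

The geometric starting point is due to Mak and Wu: the graph of $\tau$ is obtained from $\Delta$ by $\ell$ surgeries with $P$. We give an explicit version of their cobordisms, show that they are unobstructed, and extract triangles by the method of Biran and Cornea \cite{BC}. Restriction of bounding cochains to the ends of a cobordism was used by Hicks \cite{Hi}. A count of dimensions determines the connecting maps.

The main difficulty is that the cobordisms equip the graph with \emph{some} bounding cochain, and the possible ones are parametrized by odd cohomology classes of $M$. To show that it is the push-forward of $b$, we count holomorphic sections of a filling of the mapping torus of $\tau$, following \cite{Se,Oh,Pe,WW}. For a projective space the resulting morphism does not annihilate $HF(P,\Delta)$, so the analogue of Seidel's vanishing theorem fails. We correct it by counting sections through cycles in the filling.

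The virtual techniques are those of \cite{FOOO,FOOO2,Fu}. Section \ref{sec:review} lists what we quote, and section \ref{sec:ends} explains the choice of perturbations that we need.

\section{Basic facts on twists}\label{sec:twist}

\subsection{The twist and the half twist}

The symplectic form of a cotangent bundle is $\sum dq\wedge dp$, and Hamilton's equations include $\dot q=\partial H/\partial p$. On $\C$ we use $z=s+ih$ and $ds\wedge dh$.

Give $Q$ its symmetric metric of diameter $\pi$. All geodesics are simple and closed of length $2\pi$. Thus the flow $\sigma_\theta$ of $\mu(\xi)=|\xi|$ is a free circle action on $T^*Q\setminus Q$. We use the following standard facts \cite[Chapter 3]{Be}.

The isometry group is transitive on the unit cotangent bundle $S^*Q$. The function $F=\cos(\operatorname{dist})$ on $P$ is smooth and Morse-Bott. Its critical manifolds are the diagonal $Z_0$ and $Z_1=\{\operatorname{dist}=\pi\}$. The latter is a bundle over $Q$ whose fiber is a point for a sphere and a hyperplane for a projective space. We read the index of $Z_j$ modulo $2$. In $(T^*Q)^-\times T^*Q=T^*P$, the closure of $\{(\xi,\sigma_{j\pi}\xi)\}$ is the conormal bundle of $Z_j$.

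\emph{Until subsection \ref{sec:graded} we assume that $n$ is even.} Then $P,Z_0,Z_1$ are simply connected, with torsion-free cohomology in even degrees only. The total Betti numbers $d_j$ of $Z_j$ are $d_0=m+1$ and $d_1=m(m+1)$, so
\begin{equation}\label{betti}
d_j+d_{j+1}=(m+1)^2=\dim H^*(P).
\end{equation}
The space $P\setminus Z_j$ is a disc bundle over $Z_{j+1}$, so $H^*(P,Z_j)$ is even as well. Hence, with any coefficients,
\begin{equation}\label{inj}
H^*(P,Z_j)\to H^*(P)\quad\text{is injective.}
\end{equation}

Fix a Weinstein neighborhood $U=\{\mu<r_0\}\subset M$. A \emph{profile of radius $r$} is a smooth function $\nu:[0,\infty)\to[0,\pi]$ equal to $\pi$ on $[0,r/2]$ and to $0$ on $[2r,\infty)$. For $4r<r_0$ let $\Gamma_j\subset X$ be the closure of
$$
\{(\xi,\sigma_{-j\nu(|\xi|)}\xi)\mid\xi\ne0\},
$$
extended by the diagonal outside $U\times U$. This is a smooth Lagrangian, since near $P$ it is the conormal bundle of $Z_j$. We have $\Gamma_0=\Delta$, and $\Gamma_\ell$ is the graph of a symplectomorphism $\tau$. This is the right-handed twist. Its Hamiltonian isotopy class does not depend on $\nu$. We let $\tau$ act on relative spin structures and gradings so that nothing changes outside $U$.

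Fix a Morse-Bott function $G$ on $M$ which equals $\mu^2/2$ on $U$ and has isolated critical points elsewhere. Let $\psi_t$ be its flow. For almost all small $t>0$, the Lagrangians $P$ and $(\id\times\psi_{jt})\Gamma_j$, $0\le j\le\ell$, intersect pairwise cleanly. Indeed, $\id\times\psi_{jt}$ fixes $P$ pointwise, so $P$ meets the $j$-th one cleanly in $Z_j$. The others can meet each other only in $Z_0$, at isolated critical points of $G$, and along levels $\mu>0$ with $\nu(\mu)-t\mu\in\pi\Z$. The first two kinds are clean, and Sard's theorem takes care of the third.

From now on $\Gamma_j$ and $\tau$ denote these perturbations. The constant $t$ is always chosen last.

\subsection{An interpolating Hamiltonian}

On the half plane $\mu\ge0$ write $h+i\mu=\rho e^{i\vartheta}$ with $0\le\vartheta\le\pi$. Put
$$
K_0=h\log\rho-\mu\vartheta-h,\qquad\text{so that}\qquad \partial_hK_0=\log\rho,\quad \partial_\mu K_0=-\vartheta .
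$$
Fix an even function $\chi:\R\to[0,1]$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Given a profile $\nu$ of small radius $\e$, put $k(\mu)=\int_\mu^\infty\nu$ and
\begin{equation}\label{K}
K=\chi(h/\e)\chi(\mu/\e)K_0+\mathbf 1_{h<0}\,\big(1-\chi(h/\e)\big)k(\mu).
\end{equation}

\begin{lem}\label{lem:K}
\begin{enumerate}
\item $K=K_0$ for $\rho\le\e/2$, $K=0$ for $h\ge\e$, and $K=k$ for $h\le-\e$.
\item Near $\mu=0$, the function $K$ for $h>0$, and the function $K+\pi\mu$ for $h<0$, are smooth functions of $(h,\mu^2)$.
\item $|\partial_hK|\le A-1$ for $\rho\ge\e/2$, where $A=C|\log\e|$ and $C$ is independent of $\e$ and $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate. We have $\vartheta=\arctan(\mu/h)$ for $h>0$ and $\vartheta=\pi+\arctan(\mu/h)$ for $h<0$. Since $\arctan$ is odd and $k+\pi\mu$ is constant near $0$, we get (2). For (3), note that $K_0=O(\e|\log\e|)$ on the support of the cut-offs and $k=O(\e)$, while the cut-offs have derivatives $O(1/\e)$.
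\end{proof}

\subsection{The cobordisms}

\begin{prop}[compare \cite{MW}]\label{cob}
Let $\nu$ have radius $r$, and let $0\le j<\ell$. There are a properly embedded Lagrangian $V_j\subset X\times\C$ and a rectangle $R\subset\C$, of width $O(|\log r|)$ and height $O(r)$, with the following properties.
\begin{enumerate}
\item Over $\C\setminus R$, $V_j$ consists of three products with horizontal rays. The ray with fiber $P$ points to the left. Those with fibers $\Gamma_j$ and $\Gamma_{j+1}$ point to the right, the former above the latter.
\item $V_j$ is homotopy equivalent to $\Gamma_j\cup_{Z_j}P$, compatibly with the inclusions of the ends $\Gamma_j$ and $P$.
\end{enumerate}
\end{prop}

\begin{proof}
First let $t=0$. Take $\e=r$ in \eqref{K}, put $K_j=K+jk$, and let $V$ be the closure of
$$
\big\{(\xi,\ \sigma_{\partial_\mu K_j}\xi,\ \partial_hK_j+ih)\ \big|\ \xi\neq0,\ h\in\R\big\}.
$$
For $\xi\ne0$ this is the image of $\Delta\times i\R$ under the time-one flow of $K_j$ on the last two factors, so it is Lagrangian. It equals $\Delta\times i\R$ for $\mu\ge2r$, and hence extends to $X\times\C$.

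Near $\mu=0$, Lemma \ref{lem:K}(2) shows that $V$ is the image, under a smooth Hamiltonian flow, of the product of $i\R$ with the conormal bundle of $Z_j$ (for $h>0$) or of $Z_{j+1}$ (for $h<0$). Thus $V$ is smooth and embedded. For $h\ge r$ and $h\le-r$ it is the product of a vertical ray with $\Gamma_j$ and $\Gamma_{j+1}$ respectively.

For $\rho<r/2$ we have $s=\log\rho$, and the angle of rotation is $-j\pi-\vartheta$. Therefore $h=e^s\cos\vartheta=(-1)^je^sF$. Over $(P\setminus(Z_0\cup Z_1))\times\R$, this part of $V$ is the graph of a closed one-form $\alpha$ with $\mathcal L_{\partial_s}\alpha=\alpha$ and $\alpha(\partial_s)=h$. By Cartan's formula and continuity, it is the graph of $d((-1)^je^sF)$ over $P\times(-\infty,\log(r/2))$.

By Lemma \ref{lem:K}(3), this graph contains all of $V\cap\{s\le-A\}$. Multiply $e^s$ by a function of $s$ which is $1$ for $s\ge-A$ and $0$ for $s\le-A-1$. This produces the left end. Bend the vertical rays to the right at the heights $\pm2r$.

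For $t>0$, apply to the last two factors the time-one flow of $g(h)G$, where $g=jt$ for $h\ge r$ and $g=(j+1)t$ for $h\le-r$. This fixes the left end and proves (1).

For (2) we may use $V$. Its part over $U$ is the product of $S^*Q$ with $\{(h,\mu)\ne0,\ 0\le\mu<r_0\}$, with $S^*Q$ collapsed to $Z_j$ over the positive $h$-axis and to $Z_{j+1}$ over the negative one. Retract the punctured half plane onto the union of the half circle $\rho=r/4$ and the ray $h=r/4$, preserving each half axis and moving points horizontally where $\mu\ge r$. This deformation lifts to $V$. The preimages of the half circle and of the ray are copies of $P$ and $\Gamma_j$, and they meet in $Z_j$.
\end{proof}

By (2) and \eqref{inj}, the restriction
\begin{equation}\label{injV}
H^*(V_j,\Gamma_j)=H^*(P,Z_j)\longrightarrow H^*(P)
\end{equation}
is injective. Since $P$ is orientable and relatively spin, the orientation and relative spin structure of $\Gamma_j$ extend over $V_j$. They induce such structures on $\Gamma_{j+1}$. Starting from $\Delta$, we arrive at the structures on $\Gamma_\ell$ given by $\tau$, because the two agree outside $U\times U$ and $Q$ has codimension at least two.

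\section{Floer cohomology; review}\label{sec:review}

Let $\Lambda_0\subset\Lambda$ be the Novikov ring and $\Lambda_+$ its maximal ideal. Consider a finite collection of closed, oriented, relatively spin Lagrangians with pairwise clean intersections. To it, \cite[\S3]{Fu} associates a gapped, strictly unital, curved $A_\infty$ category over $\Lambda_0$. The morphisms are differential forms on the intersections. The choices, including the almost complex structure $J$, change the category only by a pseudo-isotopy \cite[\S14]{Fu}. This defines the push-forward of bounding cochains by symplectomorphisms.

The boundary of a strip contributing to $CF(L,L')$ runs counterclockwise from the output to the input along $L$. Constant discs and constant strips are regular, and we leave them unperturbed. So the energy zero operations on $CF(L,L)$, and on its bimodules $CF(L,L')$, are the exterior derivative and the wedge product.

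Two objects of a $\Lambda_0$-linear category are \emph{$w$-equivalent} if there are closed even morphisms in both directions whose two composites are cohomologous to $T^w\id$. We identify a functor with its graph bimodule. Isomorphisms of functors are thus quasi-isomorphisms of bimodules, over any finite collection of branes in general position.

\begin{thm}\label{quote}
\begin{enumerate}
\item \cite[\S15]{Fu} If $\phi$ is a Hamiltonian diffeomorphism of Hofer norm less than $w/2$, then $(L,b)$ and $(\phi L,\phi_*b)$ are $w$-equivalent.
\item \cite[Theorem 1.9]{FOOO3} The diagonal $\Delta\subset M^-\times M$ is unobstructed.
\item \cite[\S\S5--7, 14, 16]{Fu} There is an $A_\infty$ functor $\mathcal K\mapsto\Phi_{\mathcal K}$ from the Fukaya category of $M^-\times M$ to the endofunctors of that of $M$. It is independent of choices, and hence natural under symplectomorphisms of either factor. Products of branes are branes and, up to shifts,
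$$
HF(L\times L',\mathcal K)\cong HF(L',\Phi_{\mathcal K}L),\qquad \Phi_{L\times L'}\cong CF(L,\cdot)\otimes L'.
$$
\end{enumerate}
\end{thm}

\begin{lem}\label{diag}
For every $b$, the functor $\Phi_{(\Delta,b)}$ is an equivalence which preserves underlying Lagrangians. The brane $(\operatorname{graph}\tau,(\id\times\tau)_*b)$ induces $\tau_*\circ\Phi_{(\Delta,b)}$.
\end{lem}

\begin{proof}
The functor represents the quilted complex of $(L,\Delta,L')$, whose underlying space is $CF(L,L')$. For $L=L'$ the function $1$ is a cyclic element for both actions. By \cite[\S6]{Fu}, a bounding cochain on either side determines a unique one on the other side for which $1$ is closed. This bijection is the action on objects. Multiplication by $1$ on either side is an isomorphism modulo $\Lambda_+$, hence an isomorphism, which gives full faithfulness. The last assertion is naturality.
\end{proof}

\begin{lem}\label{even}
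\begin{enumerate}
\item Let two branes intersect cleanly in a connected, simply connected manifold $Z$ with $H^{odd}(Z)=0$. Then their Floer cohomology over $\Lambda_0$ is free, lies in one parity, and reduces modulo $\Lambda_+$ to $H^*(Z)$.
\item Suppose that $P$ is unobstructed. Then its bounding cochains are all gauge equivalent. If $b$ is an odd cochain of positive valuation on $P$ whose curvature $\m_0^b$ has leading term $T^\lambda o$, then $o$ is exact.
\end{enumerate}
\end{lem}

\begin{proof}
Pass to canonical models \cite[\S5.4]{FOOO}. In (1) the differential on $H^*(Z)\otimes\Lambda_0$ vanishes by parity.

For (2), let $\mathfrak f$ be a homotopy equivalence from $CF(P)$ to its canonical model, which has no odd elements. This gives uniqueness. Moreover, for every odd $b$ of positive valuation, $\mathfrak f^b_1(\m_0^b)$ is the curvature of the canonical model. Taking for $b$ a bounding cochain shows that this curvature is zero. For general $b$, the leading term of $\mathfrak f^b_1(\m_0^b)=0$ gives $[o]=0$.
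\end{proof}

\section{Lagrangians with cylindrical ends}\label{sec:ends}

\subsection{The setting}

\begin{defn}
A \emph{fibration with core} with fiber $X$ consists of a symplectic manifold $\widehat X$, a compact subset called the core, a closed rectangle $R\subset\C$, and a flat symplectic $X$-bundle $\pi$ from the complement of the core to $\C\setminus R$. We require that the symplectic form be the product form in flat charts, and that preimages of bounded sets be relatively compact in $\widehat X$.
\end{defn}

We use compatible almost complex structures of the form $J_z\oplus i$ in flat charts. There is no condition on the core. We fix a trivialization over the half plane to the right of $R$, and take $J_z=J$ there.

A properly embedded Lagrangian $W\subset\widehat X$ is \emph{cylindrical} if, outside the core, it is locally a product over a one-dimensional submanifold of $\C\setminus R$ with the following properties. All complementary components are unbounded. The ends are horizontal rays, along which $J_z=J$. The part to the right of $R$ consists of two such rays. We call their fibers $L_+$ (the upper one) and $L_-$.

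Let $\gamma'$ be the vertical line at distance one to the right of $R$. It meets the rays in points $z_\pm$. Together with $\pi(W)$ it cuts out a single bounded component $\Omega$ of $\C\setminus R$. Let $\CN$ be a clean collection in $X$ containing the fibers of all ends of $W$. We test $W$ against the Lagrangians $N\times\gamma'$ with $N\in\CN$.

To apply the theory of compact Lagrangians we close everything up. Take two copies of the part of $\widehat X$ over a large disc. Join corresponding ends of the two copies of $W$ by products of $X$ with a band. Join the two ends of $\gamma'$ in the first copy by one more band. Finally complete the base by cylindrical ends. The result is a tame symplectic manifold containing the double of $W$ and the Lagrangians $N\times S^1$, and unbounded complementary components remain unbounded. Compactness of the ambient manifold enters the construction of the category and Theorem \ref{quote}(1) only through Gromov compactness, which holds here. We keep the same notation after closing up.

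\begin{lem}\label{confine}
The following stable holomorphic curves lie in a single fiber:
\begin{enumerate}
\item discs on $W$ which meet the complement of the core;
\item polygons on the Lagrangians $N\times\gamma'$;
\item polygons with one side on $W$ and the others on Lagrangians $N\times\gamma'$, if both ends of the side on $W$ lie over the same point $z_\pm$.
\end{enumerate}
Moreover, the operations on $CF(N\times\gamma',W)$ have no component with input over $z_-$ and output over $z_+$.
\end{lem}

\begin{proof}
Remove from the base the rectangle (both rectangles, after doubling) and the projections of the boundary conditions. Over each remaining component, $\pi\circ u$ is proper and holomorphic. So it has a nonnegative degree, which is zero if the component is unbounded.

Suppose that all components adjacent to a point $z$ have degree zero. By the open mapping theorem, $\pi\circ u$ is constant near each preimage of $z$. Since the domain is connected, $u$ either misses the fiber over $z$ or lies in it. This proves (1) and (2).

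The region to the right of $\Omega$ is unbounded. So the degree over $\Omega$ is the net number of times that the boundary runs along $\gamma'$ from $z_-$ up to $z_+$. The net multiplicity on the rest of $\gamma'$ is zero, as both of its sides are unbounded. Hence the degree is $0$ in case (3), and it would be $-1$ for an input over $z_-$ and an output over $z_+$.
\end{proof}

\subsection{The maps $\kappa$ and $\kappa^\eta$}

Write $Y(L)=CF(\cdot,L)$ for the Yoneda module over $\CN$. The \emph{fiber} of a morphism is its cone shifted by $-1$.

\begin{prop}\label{ends}
Given the perturbation data defining the category $\CN$, the data for $\widehat X$ can be chosen so that the following hold.
\begin{enumerate}
\item Restriction to the fiber $L$ of an end is a strict $A_\infty$ homomorphism $CF(W)\to CF(L)$. Forms which are pulled back from the fiber along each end form a subalgebra. If $W=L\times\gamma$ for a path $\gamma$ avoiding $R$, then $CF(W)$ is the pseudo-isotopy associated with the family $(J_z)_{z\in\gamma}$.
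\item Let $b$ be a bounding cochain in that subalgebra, with restrictions $b_\pm$ to $L_\pm$. Then $N\mapsto CF(N\times\gamma',(W,b))$ is a module over $\CN$. Up to shift, it is the fiber of an even morphism
$$
\kappa:Y(L_+,b_+)\to Y(L_-,b_-),
$$
which counts the polygons of degree one over $\Omega$.
\item Suppose that $W$ misses the core, and let $\eta$ be a closed form of even degree supported in the interior of the core. Counting the same polygons with one interior marked point, at which $\eta$ is inserted, defines another even module morphism $\kappa^\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
At a curve contained in a fiber, the linearized operator is triangular with respect to the vertical and horizontal directions. The horizontal part is the standard Cauchy-Riemann operator on a trivial line bundle. In cases (1) and (2) of Lemma \ref{confine} its boundary condition is a fixed real line, so it is surjective and its kernel is the tangent line of the base curve. In case (3) the boundary condition consists of two transverse lines, and it is invertible.

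We may therefore use vertical obstruction spaces, namely those chosen for $X$, or for the family $(J_z)$. A solution of the thickened equation then has holomorphic projection, so it too lies in a fiber. Thus the Kuranishi charts are those for $X$ in case (3), and their products with, or families over, the base curve in cases (1) and (2). We use the corresponding CF-perturbations. The orientations differ from those for $X$ only by the determinant line of the horizontal operator, which in case (3) amounts to a shift.

Every boundary factor of such a curve is again of one of these types. So these choices are compatible with the boundary decompositions and with forgetting marked points. The relative form of the inductive construction \cite{FOOO2,Fu} extends them to the other moduli spaces. We make the same choices for discs on the two copies of $W$. The pseudo-isotopies between successive energy cut levels are chosen in the same fiberwise manner. The formula which extends a structure along a pseudo-isotopy commutes with strict homomorphisms, so the identifications persist in the limit.

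This proves (1). A cochain $b$ as in (2), used on both copies, is a bounding cochain on the double. Pull-back of forms is a strict functor $N\mapsto N\times\gamma'$, so we obtain a module over $\CN$. By Lemma \ref{confine}, the part over $z_-$ is a submodule. The submodule and the quotient are $Y(L_-,b_-)$ and $Y(L_+,b_+)$, with shifts of opposite parity. The remaining structure maps form $\kappa$. This proves (2).

For (3), add an interior marked point as in the definition of the operator $\mathfrak q$ \cite[\S3.8]{FOOO}, \cite{AFOOO}, again with vertical obstruction spaces on curves in fibers. A codimension one boundary face consists of one polygon of degree one over $\Omega$ and one curve in a fiber. If the interior point lies on the latter, the pull-back of $\eta$ is zero. Since $d\eta=0$, Stokes' formula over the other faces is the equation for a module morphism.
\end{proof}

By the Yoneda lemma we may regard $\kappa$ and $\kappa^\eta$ as elements of $HF(L_+,L_-;\Lambda_0)$, namely their values on the unit.

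\begin{prop}[compare \cite{BC}]\label{cone}
Let $\widehat X=X\times\C$, let $R$ have width at least one, and let $W$ have exactly one further end, which points to the left and has fiber $L$. Then the fiber of $\kappa$ is $w$-equivalent to a shift of $L$, equipped with some bounding cochain. Here $w\le C\operatorname{area}(R)$ for a universal constant $C$.
\end{prop}

\begin{proof}
Center $R$ on the real axis and translate it to the right past $\gamma'$. This translation is generated by a multiple of $h$. Cut the Hamiltonian off just above and below $R$, and very far to the left and right, and take the disc used for closing up to contain its support. We get a Hamiltonian diffeomorphism $\phi$ whose Hofer norm is at most a constant times $\operatorname{area}(R)$.

Over a vertical strip around $\gamma'$, the Lagrangian $W'=\phi(W)$ is the product of $L$ with one horizontal segment. After a small perturbation of $\phi$ which preserves this property, $W'$ is transverse to $W$.

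All regions adjacent to the segment are unbounded. So the proofs of Lemma \ref{confine} and Proposition \ref{ends} apply to $W'$ over the strip. They show that $\phi_*b$ restricts to a bounding cochain $b_L$ on $L$, and that $CF(\cdot\times\gamma',(W',\phi_*b))$ is a shift of $Y(L,b_L)$.

By Theorem \ref{quote}(1), $(W,b)$ and $(W',\phi_*b)$ are $w$-equivalent. Hence so are the modules which they define over $\CN$. The Yoneda lemma finishes the proof.
\end{proof}

\section{The triangles of the cobordisms}

From now on $P$ is unobstructed and $b_0=b$ is a bounding cochain on $\Delta$.

\begin{prop}\label{tri}
There are bounding cochains $b_j$ on $\Gamma_j$ and even classes
$$
\kappa_j\in HF\big((\Gamma_j,b_j),(\Gamma_{j+1},b_{j+1});\Lambda_0\big),\qquad 0\le j<\ell,
$$
whose fibers are $w$-equivalent to shifts of $P$, with $w=O(r|\log r|)$. The module $HF(P,\Gamma_j;\Lambda_0)$ is free of rank $d_j$ and lies in one parity. The parities for $j$ and $j+1$ are opposite.
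\end{prop}

\begin{proof}
Given $b_j$, we construct a bounding cochain $\beta$ on $V_j$ which restricts to $b_j$. We work in the subalgebra of Proposition \ref{ends}(1) and start with any gapped odd extension of positive valuation.

Let $T^\lambda o$ be the leading term of $\m_0^\beta$. The $A_\infty$ relations give $do=0$, and $o$ vanishes on the end $\Gamma_j$. Its restriction to $P$ is exact by Lemma \ref{even}(2). By \eqref{injV}, $o$ has an odd primitive which vanishes on the end $\Gamma_j$. Adding $\pm T^\lambda$ times this primitive to $\beta$ removes the leading term. The exponents lie in a discrete monoid, so the process converges.

Let $b_{j+1}$ be the restriction of $\beta$ to $\Gamma_{j+1}$. Propositions \ref{cob} and \ref{cone} give $\kappa_j$ and the bound on $w$. Lemma \ref{even}(1) gives freeness and the ranks.

Over $\Lambda$ we have an exact triangle $P[\epsilon_j]\to\Gamma_j\to\Gamma_{j+1}\to$. Let $\varrho$ be the rank of $HF(P,P[\epsilon_j])\to HF(P,\Gamma_j)$. Exactness gives
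\begin{equation}\label{rank}
d_{j+1}=(m+1)^2+d_j-2\varrho .
\end{equation}
By \eqref{betti}, $\varrho=d_j$, so the map is onto. Thus $HF(P,\Gamma_{j+1})$ is its kernel shifted by one, which proves the assertion about parities.
\end{proof}

To prove Theorem \ref{kernel} it remains to compare $b_\ell$ with $(\id\times\tau)_*b$.

\section{A filling and its pseudo-holomorphic sections}

\subsection{The filling}

The following is an explicit substitute for the Lefschetz and Lefschetz-Bott fibrations of \cite{Se,Pe,WW}. We need no projection on the core, so bubbles through critical points play no role.

\begin{prop}\label{fill}
Let $\delta=r$ if $\ell=1$, and let $0<\delta\le r/4$ if $\ell=2$. For a suitable profile of radius $r$ there is a fibration with core $E$, with fiber $M$ and rectangle $R=[-A,A]\times[-\delta,\delta]$, where $A=O(|\log\delta|)$. It has the following properties.
\begin{enumerate}
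\item There are open symplectic embeddings $j_\pm:M\times\C\to E$ with $j_-=j_+$ for $h\ge\delta$ and $j_-=j_+\circ(\tau\times\id)$ for $h\le-\delta$. Both are flat charts above and below $R$. In addition, $j_+$ is one to the right of $R$ and $j_-$ is one to the left.
\item For $t=0$ we have $j_+=j_-$ on $(M\setminus\{\mu\le2r\})\times\C$ and, if $\ell=2$, also on $\{\mu<r/2\}\times\C$.
\item Let $\ell=2$ and $\alpha\in H^*(Q)$. There is a closed form $\eta_\alpha$, supported in the interior of the core and vanishing on $j_+((M\setminus U)\times\C)$, whose integral along the fibers of $j_+(Q\times\C)\to Q$ represents $\alpha$.
\item The background class extends over $E$.
\end{enumerate}
\end{prop}

\begin{proof}
We first take $t=0$.

\emph{The model.} For $c\ge1$ write $T^*S^c=\{(q,\xi)\mid |q|=1,\ q\cdot\xi=0\}$. Define maps $\iota_\pm:T^*S^c\times\C\to T^*\R^{c+1}$ by
$$
\iota_+=\big(e^sq,\ e^{-s}(\xi+hq)\big),\qquad \iota_-=\big(e^s(hq-\xi),\ e^{-s}q\big).
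$$
In coordinates $(u,v)$ on the target,
$$
\iota_+^*(v\,du)=\iota_-^*(-u\,dv)=\xi\,dq+h\,ds .
$$
So these are symplectomorphisms onto $\{u\ne0\}$ and $\{v\ne0\}$. Both satisfy $u\cdot v=h$, $u\wedge v=q\wedge\xi$ and $|u||v|=\rho$. The transition $\iota_+^{-1}\iota_-$ adds $\log\rho$ to $s$ and applies $\sigma_{-\vartheta}$. It is therefore the time-one flow of $K_0$.

Define $K$ by \eqref{K} with $\e=\delta$ and the profile $\pi\chi(\mu/\delta)$, so that $K=0$ for $\mu\ge\delta$. Remove $\{\rho=0\}$ from $T^*S^c\times\C$, and glue in $\{|u||v|<\delta/2\}$ by $\iota_+$ along $\{0<\rho<\delta/2\}$. The result $E^c$ is Hausdorff, since $\rho$ is continuous on it.

Let $j_+$ be the identity on $\{\rho>0\}$ and $\iota_+$ on $\{\rho<\delta/2\}$. Let $j_-$ be the time-one flow of $K$ on $\{\rho>0\}$ and $\iota_-$ on $\{\rho<\delta/2\}$. The $s$-coordinates of the two charts satisfy $s_+-s_-=\partial_hK\le A-1$. Hence the regions $\{s_+>A\}$ and $\{s_-<-A\}$ are disjoint. Together with $\{|h|>\delta\}$ they form a flat bundle over $\C\setminus R$.

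The rest is the core. Where $\rho\ge\delta/4$, the difference $s_+-s_-$ is bounded, so $s_+$ is bounded on the core. Where $\rho\le\delta/4$, the core is given by $|u|,|v|\le e^A$. Thus the part of the core over a bounded range of $\mu$ is compact.

\emph{The case $\ell=1$.} Take $c=n$ and glue $E^n$ to the product over the rest of $M$. Then $E$ is homotopy equivalent to $M$ with a cell attached along $Q$. The background class vanishes on the relatively spin sphere $Q$, so it extends.

\emph{The case $\ell=2$.} Take $c=1$. Rotation acts on $E^1$ with moment map $p=u\wedge v$, and $j_\pm$ are equivariant. Form the symplectic quotient
$$
\{(\xi,e)\in T^*Q\times E^1\mid \mu(\xi)-r=p(e),\ |p(e)|<r/2\}/S^1
$$
by the free antidiagonal action. The same operation turns $T^*S^1$ into the shell $\{|\mu-r|<r/2\}$, and rotations into $\sigma_\theta$. For $|p|\ge\delta$ the quotient is a product with $\C$, so we can glue it to the product over the rest of $M$. The transition below $R$ is $\sigma_{-2\nu}$, where
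$$
2\nu=\pi\chi\big((\mu-r)/\delta\big)\quad(\mu\ge r),\qquad 2\nu=2\pi-\pi\chi\big((\mu-r)/\delta\big)\quad(\mu\le r).
$$
This $\nu$ is a profile of radius $r$, so we have (1) and (2).

Let $B=\{\mu=r\}/S^1$. It is a compact symplectic manifold which is homogeneous under a compact semisimple group. Hence it is a coadjoint orbit, and has only even cohomology. The disc $\{v=0,\ |u|\le1\}\subset E^1$ gives a disc bundle $D\subset E$ over $B$. The union
$$
\overline Q=j_+(\{\mu\le r\}\times\{0\})\cup D
$$
is a closed oriented piecewise smooth submanifold of codimension two in the interior of the core. It meets $j_+(Q\times\C)$ transversely in $Q$.

By the Thom isomorphism, $H^*(\overline Q,Q)\cong H^{*-2}(B)$ is even. So $H^*(\overline Q)\to H^*(Q)$ is onto, with any coefficients. Extend $\alpha$ to a class $\overline\alpha$ on $\overline Q$, and let $\eta_\alpha$ be Poincar\'e dual to $\overline\alpha\cap[\overline Q]$ in a small neighborhood of $\overline Q$. This proves (3). Since $E\simeq M\cup D=M\cup\overline Q$, surjectivity with $\Z_2$ coefficients proves (4).

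Finally, for $t>0$, precompose $j_-$ with the time-one flow of $g(h)G$, where $g=0$ for $h\ge\delta$ and $g=\ell t$ for $h\le-\delta$. This changes $s_-$ by less than one, so the argument above is unaffected.
\end{proof}

\subsection{Choice of constants}\label{sec:const}

Write $\Gamma=\Gamma_\ell$ and $\widehat X=M^-\times E$. Let $\gamma$ be a U-shaped path around $R$, at distance at most one from its left side, whose ends point to the right at the heights $\pm2\delta$. Put
$$
W=\{(y,j_-(y,z))\mid y\in M,\ z\in\gamma\}.
$$
This is a cylindrical Lagrangian which misses the core, with $L_+=\Delta$ and $L_-=\Gamma$. By Proposition \ref{ends}(1), its algebra is a pseudo-isotopy of $CF(\Delta)$ from $J$ to $(\id\times\tau)^*J$. So $b$ extends over $W$. By the definition of push-forward, the restriction of the extension to $\Gamma$ is $b'=(\id\times\tau)_*b$. We write $\Gamma'=(\Gamma,b')$.

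The planar bigon bounded by $\gamma$ and $\gamma'$ has area $a=O(\delta|\log\delta|)$.

Fix $J$ on $X$. Fix a Darboux ball $O\subset(M\setminus\overline U)^2$ centered on $\Delta$, and a Lagrangian torus $N\subset O$ which meets $\Delta$ transversely in a nonempty set. For $y\in N\cap\Delta$ let $y'\in N\cap\Gamma$ be the nearby point. We take $\CN=\{N,P,\Gamma_0,\dots,\Gamma_\ell\}$.

There is $\hbar>0$, independent of $r$ and $\delta$, such that for small $t$:
\begin{equation}\label{gap}
\begin{gathered}
\text{nonconstant stable discs on $N$ or $\Gamma$, and nonconstant stable}\\
\text{strips on $(N,\Delta)$ or $(N,\Gamma)$, have area at least $\hbar$.}
\end{gathered}
\end{equation}
Indeed, outside $\{\mu\le r_0/2\}^2$ the Lagrangian $\Gamma$ is a small perturbation of $\Delta$. So the monotonicity lemma gives a uniform bound for every curve which has a point outside $U\times U$. A disc on $\Gamma$ inside $U\times U$ is constant, because the symplectic form is exact there and $\Gamma\cap(U\times U)$ is simply connected.

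The torus $N$ need not be unobstructed. By \eqref{gap} it is an object modulo $T^\hbar$, and $CF(N,\Delta)$ and $CF(N,\Gamma)$ have zero differential modulo $T^\hbar$.

\begin{lem}\label{thin}
After decreasing $\hbar$ independently of $r$ and $\delta$, there is an almost complex structure on $\widehat X$ with the following properties for small $t$.
\begin{enumerate}
\item If $2a<\hbar$, the strips on $(N\times\gamma',W)$ from $z_+$ to $z_-$ of area less than $\hbar$ consist of one regular strip from $y$ to $y'$ for each $y\in N\cap\Delta$. It has area less than $2a$ and lies in $O\times\C$.
\item Let $\ell=2$. There is $\hbar'>0$, depending on $r$ but not on $\delta$, for which the following holds if $2a<\hbar'$. The strips on $(P\times\gamma',W)$ from $z_+$ to $z_-$ of area less than $\hbar'$ form a regular moduli space. It is a small perturbation of the family of products of a point of $Z_0$ with the bigon.
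\end{enumerate}
\end{lem}

\begin{proof}
First let $t=0$. Both pairs still intersect cleanly. Put $O'=\{\mu<r/2\}^2$. By Proposition \ref{fill}(2), $\widehat X$ contains $O\times\C$, and also $O'\times\C$ if $\ell=2$. There $W=\Delta\times\gamma$, and we may take the almost complex structure to be $J\oplus i$.

The part of a strip in such a product region projects to a proper $J$-holomorphic curve in $O$ or $O'$, with boundary on $N\cup\Delta$ or $P\cup\Delta$. By the monotonicity lemma, a strip of small enough area therefore stays over a small tubular neighborhood of one component of $N\cap\Delta$ or $P\cap\Delta$. The threshold depends only on $(O,N,J)$ in the first case, and only on $(O',P,J)$ in the second.

In this neighborhood the symplectic form has a primitive vanishing on both Lagrangians. So the projection to $X$ is constant, and the projection to $\C$ is the Riemann map of the bigon. Both factors are regular.

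For small $t>0$, the pairs of Lagrangians are carried to those for $t=0$ by diffeomorphisms close to the identity. Choose a nearby almost complex structure. Gromov compactness and the implicit function theorem give the result, after halving the thresholds.
\end{proof}

We now fix the constants. Since $a$ and $w$ are $O(r|\log r|)$, we can choose $r$ so small that
\begin{equation}\label{small}
(n+1)(2w+2a)<\hbar
\end{equation}
for every allowed $\delta$. If $\ell=2$ we then choose $\delta$ with $2a<\hbar'$. Proposition \ref{fill} gives the profile, and $t$ is chosen last.

\subsection{A corrected vanishing theorem}

\begin{prop}\label{van}
There is an even class $\mathfrak c\in HF((\Delta,b),\Gamma';\Lambda_0)$ with the following properties.
\begin{enumerate}
\item For $y\in N\cap\Delta$, the coefficient of $y'$ in $\mathfrak c\circ y$, computed modulo $T^\hbar$, has valuation less than $2a$.
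\item If $\ell=2$, then $\mathfrak c\circ f=0$ for every $f\in HF(P,\Delta;\Lambda_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{ends} to $W$. Composition with the class $\kappa$ or $\kappa^\eta$ is induced by the linear term of the module morphism, which counts strips. By Lemma \ref{thin}(1), $\kappa$ satisfies (1). If $\ell=1$ we take $\mathfrak c=\kappa$.

Let $\ell=2$. By Lemma \ref{even}, $HF(P,\Delta;\Lambda_0)$ and $HF(P,\Gamma';\Lambda_0)$ are free, and both reduce to $H^*(Z_0)=H^*(Q)$. Choose $e$ in the first module which reduces to $1$. Since $H^*(P)\to H^*(Z_0)$ is onto, $e$ generates $HF(P,\Delta;\Lambda_0)$ over $HF(P,P;\Lambda_0)$.

Let $a'$ be the common area of the strips in Lemma \ref{thin}(2). All other strips have larger area, and inserting bounding cochains raises the valuation. Both corner evaluations of the thin family are diffeomorphisms onto $Z_0$ close to the identity. Put $\eta_i=\eta_{x^i}$. By Proposition \ref{fill}(3),
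$$
\kappa\circ e=T^{a'}g,\qquad \kappa^{\eta_i}\circ e=T^{a'}g_i\quad(0\le i\le m),
$$
where $g,g_i\in HF(P,\Gamma';\Lambda_0)$, $g$ reduces to $\pm1$, and $g_i$ reduces to $\pm x^i$.

So the $g_i$ form a basis, and $g=\sum\lambda_ig_i$ with $\lambda_i\in\Lambda_0$. Put
$$
\mathfrak c=\kappa-\sum_i\lambda_i\kappa^{\eta_i}.
$$
Then $\mathfrak c\circ e=0$, which gives (2). The forms $\eta_i$ vanish on $O\times\C$, so $\kappa^{\eta_i}\circ y=0$ modulo $T^\hbar$. Hence (1) still holds.
\end{proof}

\section{Construction of the long exact sequence}

\subsection{The bounding cochain on the graph}

\begin{lem}\label{inv}
Let $\zeta\in CF((\Gamma,b_\ell),(\Gamma,b');\Lambda_0)$ be closed and even. Let $\zeta_0$ be its component of form degree zero, and let $v$ be the valuation of $\zeta_0$. If $(n+1)v<\hbar$, then $\zeta$ is an isomorphism over $\Lambda$.
\end{lem}

\begin{proof}
By \eqref{gap}, $CF(\Gamma)$ is the de Rham algebra modulo $T^\hbar$. The one-form component of the equation for $\zeta$ says that $d\zeta_0\equiv\zeta_0\theta$ modulo $T^\hbar$, where $\theta$ has positive valuation. So the leading coefficient of $\zeta_0$ is a nonzero constant, and $\zeta_0$ is $T^v$ times a unit.

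As $\dim\Gamma=2n$, we have $(\zeta-\zeta_0)^{n+1}=0$. Hence $\zeta$ has an inverse for the wedge product, of valuation at least $-(n+1)v$.

For any bounding cochain $b''$ on $\Gamma$, composition with $\zeta$ is a chain map
$$
CF((\Gamma,b''),(\Gamma,b_\ell))\to CF((\Gamma,b''),(\Gamma,b')),
$$
which up to signs is the wedge product with $\zeta$ modulo $T^\hbar$. A Neumann series inverts it over $\Lambda$. The choices $b''=b'$ and $b''=b_\ell$ show that $\zeta$ is invertible in cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
We construct even classes $\mathfrak c_j:(\Gamma_j,b_j)\to\Gamma'$ over $\Lambda_0$ with
$$
\mathfrak c_0=\mathfrak c,\qquad \mathfrak c_{j+1}\circ\kappa_j=T^w\mathfrak c_j .
$$
Suppose that $\mathfrak c_j$ is given, with $j<\ell$. It annihilates $HF(P,\Gamma_j;\Lambda_0)$. For $j=\ell-1$ this follows from the parities in Proposition \ref{tri}, which do not depend on bounding cochains. In the remaining case, $j=0$ and $\ell=2$, it is Proposition \ref{van}(2).

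On the fiber of $\kappa_j$, the endomorphism $T^w\id$ factors through a shift of $P$. So $T^w\mathfrak c_j$ vanishes on this fiber, and therefore factors through $\kappa_j$. This defines $\mathfrak c_{j+1}$.

Let $\zeta$ be a cocycle representing $\mathfrak c_\ell$. Then
$$
\zeta\circ\kappa_{\ell-1}\circ\cdots\circ\kappa_0=T^{\ell w}\mathfrak c .
$$
Compose both sides with a point $y\in N\cap\Delta$, working modulo $T^\hbar$. By \eqref{gap}, $\zeta$ acts diagonally on $CF(N,\Gamma)$, multiplying $y'$ by $\pm\zeta_0(y')$. So on the left the coefficient of $y'$ is divisible by $\zeta_0(y')$. On the right it has valuation less than $2w+2a<\hbar$, by Proposition \ref{van}(1).

Hence $\zeta_0$ has valuation less than $2w+2a$. By \eqref{small} and Lemma \ref{inv}, $(\Gamma,b_\ell)\cong\Gamma'$ over $\Lambda$. The theorem now follows from Proposition \ref{tri}. By Theorem \ref{quote}(1), it holds for every twist in the Hamiltonian isotopy class of $\tau$.
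\end{proof}

\subsection{The connecting maps}

\begin{proof}[Proof of Theorem \ref{main} for even $n$]
By Theorem \ref{quote}, $P$ and $\Delta$ are unobstructed. Apply $\Phi$ to the triangles of Theorem \ref{kernel}, and precompose with the inverse of $\Phi_{(\Delta,b)}$. This equivalence preserves $Q$ up to isomorphism and shift, since $Q$ is simply connected and $H^{odd}(Q)=0$. By Lemma \ref{diag} we obtain exact triangles of functors
$$
\CP[\epsilon_j]\xrightarrow{\ f_j\ }\mathcal H_j\to\mathcal H_{j+1}\to,\qquad \mathcal H_0=\id,\quad \mathcal H_\ell=\tau_* .
$$

Put $\mathcal A=HF(Q,Q)$. By Lemma \ref{even}(1), the powers $1,x,\dots,x^m$ of any lift of $x$ form a basis, so $\mathcal A$ is even and commutative. The Yoneda lemma gives
$$
\Hom^*(\CP,\CP)=\mathcal A\otimes\mathcal A,\qquad \Hom^*(\CP,\mathcal H_j)=HF(Q,\mathcal H_jQ).
$$
The last space has dimension $d_j$, by Theorem \ref{quote}(3). The count \eqref{rank} now shows that $f_j$ generates $\Hom^*(\CP,\mathcal H_j)$ as a module over $\mathcal A\otimes\mathcal A$.

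Over a finite-dimensional commutative algebra, two generators of a cyclic module differ by a unit, because units lift from quotients. The module $\Hom^*(\CP,\id)=\mathcal A$ is generated by $ev$. So $f_0$ differs from $ev$ by an automorphism of $\CP$, and $\mathcal H_1\cong T_Q$. This settles the case $\ell=1$.

Let $\ell=2$. The triangle defining $T_Q$ identifies $\Hom^*(\CP[1],T_Q)$ with the kernel of the multiplication $\mathcal A\otimes\mathcal A\to\mathcal A$. This ideal is generated by $x\otimes1-1\otimes x$. So, up to an automorphism of $\CP$, $f_1$ is the morphism corresponding to that element. Its cone is the totalization of
$$
\CP\xrightarrow{\,x\otimes1-1\otimes x\,}\CP\xrightarrow{\,ev\,}\id .
$$
This totalization is unique because $\Hom^{odd}(\CP,\id)=0$, and it is $P_Q$. Hence $\tau_*\cong P_Q$.

Finally, evaluate on $L_0$ and apply $HF(\cdot,L_1)$. We have
$$
HF(\CP L_0,L_1)=\Hom_\Lambda\big(HF(Q,L_0),HF(Q,L_1)\big).
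$$
The element $x\otimes1-1\otimes x$ acts on this space as the commutator with $x$. Its kernel and cokernel are $\Ext^0_{\Lambda[x]}$ and $\Ext^1_{\Lambda[x]}$. This gives \eqref{les}.
\end{proof}

\subsection{The Calabi-Yau setting}\label{sec:graded}

It remains to add gradings and to include spheres of odd dimension. The degree one component of a bounding cochain on $\Delta$ is again a bounding cochain, so we may take $b$ of degree one.

Since $H^1(V_j,\Gamma_j)=0$, the grading of $\Gamma_j$ extends over $V_j$. We choose the quadratic differential on each band so that the closed-up Lagrangians are graded. The auxiliary torus $N$ needs no grading. The construction in Proposition \ref{tri} then produces cochains $b_j$ of degree one and graded triangles.

Let $n$ be even. The differential on $CF((\Gamma,b_\ell),\Gamma')$ is homogeneous, so $\zeta_0$ is closed. By Lemma \ref{inv} it is an isomorphism of degree zero. The morphisms $f_j$ are homogeneous generators, so they are nonzero scalar multiples of $ev$ and of $x\otimes1-1\otimes x$. This gives the graded statement.

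Let $Q=S^n$ with $n\ge3$ odd. Sections \ref{sec:twist}--\ref{sec:ends} and the construction of $\mathfrak c=\kappa$ apply with $\ell=1$, and each use of parity is replaced by one of degree, as follows.

The groups $H^i(P)$ and $H^i(P,Z_0)$ vanish for $i=1,2$. So the relative spin structure and the cochain $b$ extend over $V_0$, and the bounding cochain of $P$ is unique up to gauge equivalence. No two generators of $H^*(P)$ or of $H^*(Z_j)$ have adjacent degrees. So the modules $HF(P,P)$, $HF(P,\Delta)$ and $HF(P,\Gamma)$ are free over $\Lambda_0$, of ranks $4$, $2$ and $2$.

Grade $P$ so that the generator $e$ of $HF(P,\Delta)$ has degree zero. By \eqref{rank}, $HF(P,\Gamma)$ lies in degrees $n-1$ and $2n-1$. The quadratic volume form extends over $E$, which is homotopy equivalent to $M$ with an $(n+1)$-cell attached. Thus $\mathfrak c$ is homogeneous. Its degree is zero, as one sees in the product region, where the gradings of $\Delta$ and $\Gamma$ agree. Hence $\mathfrak c\circ e=0$.

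The proof of Theorem \ref{kernel} now goes through unchanged. The morphism $f_0$ is a homogeneous generator of $\Hom^*(\CP,\id)=H^*(S^n;\Lambda)$, hence a nonzero multiple of $ev$. So $\tau_*\cong T_Q$, and the proof of Theorem \ref{main} is complete. \qed

\begin{thebibliography}{99}

\bibitem{AFOOO} M. Abouzaid, K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

\bibitem{Be} A. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{BC} P. Biran, O. Cornea, \emph{Lagrangian cobordism and Fukaya categories}, Geom. Funct. Anal. 24 (2014), 1731--1830.

\bibitem{Fu} K. Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, SIGMA 21 (2025), 031.

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

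\bibitem{FOOO3} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Antisymplectic involution and Floer cohomology}, Geom. Topol. 21 (2017), 1--106.

\bibitem{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer, 2020.

\bibitem{Ha} R. Harris, \emph{Projective twists in $A_\infty$-categories}, arXiv:1111.0538.

\bibitem{Hi} J. Hicks, \emph{Wall-crossings from Lagrangian cobordisms}, Algebr. Geom. Topol. 24 (2024).

\bibitem{HT} D. Huybrechts, R. Thomas, \emph{$\mathbb P$-objects and autoequivalences of derived categories}, Math. Res. Lett. 13 (2006), 87--98.

\bibitem{MW} C. Y. Mak, W. Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. 154 (2018), 2485--2533.

\bibitem{Oh} Y.-G. Oh, \emph{Seidel's long exact sequence on Calabi-Yau manifolds}, Kyoto J. Math. 51 (2011), 687--765.

\bibitem{Pe} T. Perutz, \emph{Lagrangian matching invariants for fibred four-manifolds I}, Geom. Topol. 11 (2007), 759--828.

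\bibitem{Sg} E. Segal, \emph{All autoequivalences are spherical twists}, Int. Math. Res. Not. (2018), 3137--3154.

\bibitem{Se0} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000), 103--149.

\bibitem{Se} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003), 1003--1063.

\bibitem{WW} K. Wehrheim, C. Woodward, \emph{Exact triangle for fibered Dehn twists}, Res. Math. Sci. 3 (2016); arXiv:1503.07614.

\end{thebibliography}

\end{document}
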